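\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Estimates of the K\"ahler-Ricci flow at singular fibers]{Higher-Order Estimates of the K\"ahler-Ricci Flow at the Singular Fibers of Isotrivial Fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

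\begin{abstract}
We consider the normalized K\"ahler-Ricci flow on a compact K\"ahler manifold with semi-ample canonical line bundle whose Iitaka fibration has biholomorphic regular fibers. Fong-Lee proved estimates of all orders, and hence a Ricci curvature bound, on compact sets disjoint from the singular fibers. We prove estimates of all orders up to and on the singular fibers, outside a subvariety of codimension at least two in the base. When the Kodaira dimension is one, or more generally when the base is smooth and the discriminant has simple normal crossings, the Ricci curvature is uniformly bounded on the whole manifold. This confirms a conjecture of Hein-Lee-Tosatti for these fibrations, in every dimension and with no condition on the singular fibers.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega_0)$ be a compact K\"ahler manifold with semi-ample canonical line bundle $K_X$, and let $\omega(t)$, $t\geq 0$, solve the normalized K\"ahler-Ricci flow
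\[
\partial_t\omega(t)=-\Ric(\omega(t))-\omega(t),\qquad \omega(0)=\omega_0 .
\]
We write $f:X\to\Sigma\subset\CP^M$ for the Iitaka fibration and assume that $\dim\Sigma=m$ and $\dim X=N=m+n$ with $m,n>0$. The singular points of $\Sigma$ and the critical values of $f$ form a subvariety $S$. Put $\Sigma^\circ=\Sigma\setminus S$ and $X^\circ=f^{-1}(\Sigma^\circ)$. The fibers over $\Sigma^\circ$ are Calabi-Yau manifolds, and $f$ is called \emph{isotrivial} if they are all biholomorphic to one manifold $Y$.

Song-Tian \cite{ST07,ST12} showed that $\omega(t)$ converges weakly to a canonical metric $\omega_\Sigma$ on the base, and in \cite{ST16} that its scalar curvature is bounded. The flow is now well understood on compact subsets of $X^\circ$. After the $C^0$ estimates of \cite{FZ,TWY}, Fong-Lee \cite{FL} adapted the method of Hein-Tosatti \cite{HT} to isotrivial fibrations. They bounded all derivatives of $g(t)$ with respect to a collapsing product metric, and deduced a local Ricci curvature bound. For general fibrations, Chu-Lee \cite{CL} proved a H\"older estimate and Hein-Lee-Tosatti \cite{HLT} proved smooth convergence with locally bounded Ricci curvature. Derivatives of the Ricci curvature were studied by Kong \cite{Kong}, and the full curvature by Fong-Y.S.Zhang \cite{FYZ}. The global Gromov-Hausdorff limit was identified by Lee-Tosatti-Zhang \cite{LTZ}.

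The constants in these local estimates are not controlled as one approaches $f^{-1}(S)$. Hein-Lee-Tosatti conjectured that the Ricci curvature stays bounded there as well \cite[Remark 1.4]{HLT}; see also \cite[Section 1.1]{Kong}. They suggested that some cases in dimensions two and three might follow from parabolic versions of the gluing constructions for Calabi-Yau metrics in \cite{GW,Li}.

Our purpose is to extend the theorem of Fong-Lee to the singular fibers. We make no assumption on these fibers, which may be reducible, non-reduced or of excess dimension. We need only the following condition on the base.

For $\beta\in(0,1]^m$ and $z\in\C^m$, put $\mathbf{x}(z)=(|z_j|^{\beta_j-1}z_j)_{j}$, $r=|\mathbf{x}|$ and $\omega_\beta=\ddb r^2$. This is the flat metric with cone angle $2\pi\beta_j$ along $\{z_j=0\}$. If $\Gamma\subset U(m)$ is a finite group commuting with the map $\mathbf{x}$, then $r$ and $\omega_\beta$ descend to the cone $\cC=\C^m/\Gamma$.

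\begin{defn}\label{defn:conical}
A point of $\Sigma$ is \emph{conical} if it has a neighborhood biholomorphic to a neighborhood of the vertex of such a cone $\cC$, with the point corresponding to the vertex, so that $C^{-1}\omega_\beta\leq\omega_\Sigma\leq C\omega_\beta$ outside a proper analytic subset.
\end{defn}

If $f$ is isotrivial, there is a canonical closed form $\omega_F\geq0$ on $X^\circ$ which is a Ricci-flat metric $\omega_Y$ on $Y$ in suitable local trivializations (Lemma \ref{lma:flat}). Thus
\[
\omega_P(t)=(1-e^{-t})f^*\omega_\Sigma+e^{-t}\omega_F
\]
is locally a product metric. For $z\in\Sigma^\circ$, let $d(z)$ be the smaller of $1$ and the $\omega_\Sigma$-distance from $z$ to $S$.

\begin{thm}\label{thm:Main}
Suppose $f$ is isotrivial and $K\subset\Sigma$ is a compact set of conical points. Then for every $k\geq0$ there is $C_k$ such that the following hold for all $t\geq1$.
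\begin{enumerate}
\item[(i)] Over the points of $K\setminus S$ where $d\geq e^{-t/2}$,
\[
\left|\nabla^{k,g_P(t)}\big(g(t)-g_P(t)\big)\right|_{g_P(t)}\leq C_k\,\frac{e^{-t}\log(2+e^{t/2}d)}{d^{\,k+2}} .
\]
\item[(ii)] On all of $f^{-1}(K)$, $\ |\nabla^k\Rm(g(t))|_{g(t)}\leq C_k\,e^{(k+2)t/2}$.
\item[(iii)] On all of $f^{-1}(K)$, $\ |\nabla^k\Ric(g(t))|_{g(t)}\leq C_k\,e^{kt/2}$.
\end{enumerate}
In particular, the Ricci curvature is uniformly bounded on $f^{-1}(K)$.
\end{thm}

Every point of $\Sigma^\circ$ is conical. For $K\subset\Sigma^\circ$, part (i) gives the higher-order estimates of \cite{FL} together with the decay rate $te^{-t}$. It remains valid until the distance to $S$ is comparable to the diameter of a regular fiber, and parts (ii) and (iii) cover the remaining region. A theorem of Guenancia-P\u{a}un \cite{GP} will show that the condition on the base is automatic in codimension one.

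\begin{cor}\label{cor:codim}
If $f$ is isotrivial, there is a subvariety $Z\subset\Sigma$ of codimension at least two such that \textup{(i)--(iii)} hold for every compact $K\subset\Sigma\setminus Z$.
\end{cor}

In the following cases we obtain the conjecture of Hein-Lee-Tosatti. Case (b) is the setting of \cite[Corollary 1.3]{FL}.

\begin{cor}\label{cor:global}
Suppose $f$ is isotrivial and one of the following holds.
\begin{enumerate}
\item[(a)] $X$ has Kodaira dimension one.
\item[(b)] $\Sigma$ is smooth and the divisorial part of $S$ has simple normal crossings.
\item[(c)] $X$ is a crepant resolution of $(\Sigma'\times Y)/G$. Here $\Sigma'$ is a manifold with ample canonical bundle, and $G$ is a finite group acting diagonally, faithfully on $\Sigma'$ and freely in codimension one on the product.
\end{enumerate}
Then \textup{(i)--(iii)} hold with $K=\Sigma$. In particular, for every initial metric,
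\[
\sup_{X\times[0,\infty)}|\Ric(g(t))|_{g(t)}<\infty .
\]
\end{cor}

The curvature bound is sharp. The lower bound below is the observation of Tosatti-Y.G.Zhang \cite{TZ} that rational curves force curvature blow-up.

\begin{cor}\label{cor:sharp}
If $f$ is isotrivial, $z$ is conical and $f^{-1}(z)$ contains a rational curve, then $C^{-1}e^t\leq\sup_{f^{-1}(z)}|\Rm(g(t))|_{g(t)}\leq Ce^t$.
\end{cor}

We do not prove the conjecture in full. Our argument gives no curvature bound over non-conical points, and it does not treat fibers of varying complex structure. We also do not claim that the logarithm in (i) is necessary.

The proof uses neither gluing nor a Liouville theorem. In Section \ref{sect:cone} we show that the dilations and translations of the cone lift holomorphically to $X$, across the singular fibers. The preimage of an arbitrarily small ball in the base is therefore a copy of a piece of $X$ of definite size. In Section \ref{sect:local} we control the potential and the metric by induction on the radius of the ball, down to the scale $e^{-t/2}$. The induction rests on a Harnack inequality on cylinders, proved in Section \ref{sect:cyl}. It follows Savin's method for small perturbation solutions \cite{Savin}, which Li-Tosatti \cite{LT} have used in a different collapsing problem. Logarithmic poles are removed by B{\l}ocki's form of the Alexandrov-Bakelman-Pucci estimate \cite{Blocki}. Finally, (i) shows that the Ricci potential solves a heat equation whose source is small in $L^1$ at every scale, and a Campanato-type iteration gives (iii).

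\section{Preliminary}

From now on $f$ is isotrivial. We identify functions and forms on $\Sigma$ with their pull-backs, and write $\Delta_\omega=\tr_\omega\ddb$. The notation $a\sim b$ means $C^{-1}b\leq a\leq Cb$. We abbreviate plurisubharmonic as psh.

Let $\chi$ be the multiple of the Fubini-Study form on $\Sigma$ for which there is a smooth volume form $\Omega$ on $X$ with $\ddb\log\Omega=\chi$. We begin with two known results. For the first, see also \cite[Section 2]{LTZ}.

\begin{thm}[\cite{ST12,ST16}]\label{thm:ST}
There is a continuous $\chi$-psh function $u_\Sigma$ on $\Sigma$ such that $\omega_\Sigma=\chi+\ddb u_\Sigma$ is a smooth K\"ahler metric on $\Sigma^\circ$ and
\begin{equation}\label{eq:base}
\tbinom{N}{n}\,\omega_\Sigma^m\wedge\omega_F^n=e^{u_\Sigma}\Omega\quad\text{on }X^\circ .
\end{equation}
Here $\omega_F$ is any form restricting on each regular fiber to the Ricci-flat metric in the class of $\omega_0$. Moreover, $\omega(t)^N\sim e^{-nt}\Omega$ and $|\Scal(g(t))|\leq C$ on $X\times[0,\infty)$.
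\end{thm}

\begin{thm}[\cite{ShW}]\label{thm:local}
Suppose $\partial_s\eta=-\Ric(\eta)$ and $A^{-1}\omega_{\C^l}\leq\eta\leq A\omega_{\C^l}$ on $B_1\times[0,1]$, where $B_1\subset\C^l$. Then each derivative of $\eta$ is bounded on $B_{1/2}\times[\frac12,1]$ in terms of its order, $l$ and $A$.
\end{thm}

We also use some standard pluripotential theory. If $u$ is quasi-psh, then $e^{-au}$ is integrable on a given compact set for small $a>0$. On a compact K\"ahler manifold $(Y,\omega_Y)$, both $a$ and the integral are uniform among $\omega_Y$-psh functions of mean zero, and these functions are uniformly bounded above \cite{Tian}. A closed positive current of finite mass outside an analytic set has a closed trivial extension. A closed $(1,1)$-current of order zero supported on a proper analytic set is a linear combination of its divisorial components. For the last two facts see \cite[Chapter III.2]{Dem}.

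The next lemma is B{\l}ocki's argument \cite{Blocki}, keeping track of the dependence on the volume form.

\begin{lma}\label{lma:ABP}
Let $W$ be a geodesic ball of radius $\rho$ and center $x_1$ in a compact K\"ahler manifold $(M^l,\omega_M)$. Let $u$ be continuous on $W$ and minimal at $x_1$. Suppose $\omega_M+\ddb u\leq\omega$ as currents, where $\omega$ is a smooth K\"ahler form with $\omega^l\leq\Lambda\omega_M^l$ and $\Lambda\geq2$. If $\int_We^{-au}\omega_M^l\leq A$, then
\[
u(x_1)\geq-C(\omega_M,\rho,a,A)\log\Lambda .
\]
\end{lma}

\begin{proof}
Choose coordinates $y$ centered at $x_1$ on a ball $\{|y|\leq\rho'\}\subset W$ of definite radius $\rho'\leq\frac12$, with $\ddb|y|^2\leq\omega_M$. Let $u'$ be a sufficiently fine mollification of $u+|y|^2$. It exceeds $u'(0)$ by at least $\rho'^2/2$ on the boundary. Hence every vector of length less than $\rho'/4$ is the slope of a plane supporting $u'$ from below at an interior point. At these points $u\leq u(x_1)+1$. Also $D^2u'\geq0$ there, and $\ddb u'$ is at most the mollification of $\omega$, so
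\[
\det D^2u'\leq C\det(u'_{i\bar j})^2\leq C\Lambda^2 .
\]
By the area formula these points form a set of volume at least $c\Lambda^{-2}$. Therefore $c\Lambda^{-2}e^{-a(u(x_1)+1)}\leq A$.
\end{proof}

\begin{lma}\label{lma:flat}
There is a unique form $\omega_F$ on $X^\circ$ such that, over small balls $B\subset\Sigma^\circ$, one can identify $f^{-1}(B)$ with $B\times Y$ so that $\omega_F=\omega_Y$ is a Ricci-flat K\"ahler metric on $Y$ and $\omega_0=\omega_Y+\ddb u$.
\end{lma}

\begin{proof}
The fibration is locally trivial by the Fischer-Grauert theorem. By \cite[Proposition 3.1]{Hein}, a K\"ahler form on $B\times Y$ which is $d$-cohomologous to $\omega_Y$ becomes $\omega_Y+\ddb u$ after a biholomorphism over $B$; see \cite[Section 4]{FL} for the case of a ball. This gives local existence. Another local choice has the form $\omega_Y+\ddb u'$. It is Ricci-flat on the fibers, so $u'$ is a function on $B$. It has rank $n$, so $\ddb u'=0$. Hence the local forms agree.
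\end{proof}

The kernel of $\omega_F$ is a flat holomorphic connection on $X^\circ\to\Sigma^\circ$, with holonomy in $\mathrm{Aut}(Y,\omega_Y)$. In particular, all regular fibers are isometric to one $(Y,\omega_Y)$, and $\omega_F=\omega_Y$ in a trivialization over any ball in $\Sigma^\circ$. Equation \eqref{eq:base} gives $\Ric(\omega_\Sigma)=-\omega_\Sigma$.

Let $\underline u$ denote the fiberwise average of $u$ with respect to $\omega_F^n$. Then $w=u-\underline u$ and $\gamma=\ddb\underline u$ are globally defined on $X^\circ$ and $\Sigma^\circ$ respectively, and
\begin{equation}\label{eq:w}
\omega_0=\omega_F+\gamma+\ddb w .
\end{equation}
We have $\gamma\geq0$, since $\gamma$ is the fiberwise average of the horizontal part of $\omega_0$.

Fix a finite linear projection $\pi:\Sigma\to\CP^m$, and a hypersurface $\{\sigma=0\}\supset\pi(S)$ outside which $\pi$ is unramified. Let $L=\pi^*\log|\sigma|^2_{FS}$, normalized so that $L\leq-1$, and let $X'=\{L>-\infty\}\subset X^\circ$. The function $L$ is quasi-psh, and $-C\chi\leq\ddb L\leq0$ on $X'$.

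\begin{lma}\label{lma:log}
We have $\omega_\Sigma^m\geq c\chi^m$, $\ CL\leq w\leq C$, and
\begin{equation}\label{eq:mass}
\int_{X^\circ}(\omega_0+\omega_\Sigma+\omega_F)^N<\infty .
\end{equation}
There is also a quasi-psh function $G\leq0$ on $X$, smooth on $X'$, such that $\gamma\leq C\chi+\ddb G$ on $X'$.
\end{lma}

\begin{proof}
The function $H=\omega_0^n\wedge\chi^m/\Omega$ is locally comparable to the sum of the squared moduli of the $m\times m$ minors of $df$. By the Nullstellensatz, $e^{CL}\leq H\leq C$. By \eqref{eq:base}, $H_F=\omega_F^n\wedge\chi^m/\Omega$ is constant on each regular fiber. On that fiber $H/H_F=\omega_0^n/\omega_F^n$ has average one, so $e^{CL}\leq H_F\leq C$. The upper bound gives $\omega_\Sigma^m\geq c\chi^m$. The lower bound gives
\[
(\omega_Y+\ddb w)^n\leq e^{-CL}\omega_Y^n
\]
on each fiber in $X'$. There $w$ is an $\omega_Y$-psh function of mean zero on the \emph{fixed} manifold $(Y,\omega_Y)$. Hence $w\leq C$, and Lemma \ref{lma:ABP} gives $w\geq CL$.

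For large $A$, the function $AL-w$ is bounded above, and by \eqref{eq:w}
\[
T=\omega_0+C\chi+\ddb(AL-w)\geq\omega_F\quad\text{on }X' .
\]
So $AL-w$ extends to a quasi-psh function on $X$, and $T$ to a closed positive current. Non-pluripolar products on a compact K\"ahler manifold have finite mass \cite[Proposition 1.6]{BEGZ}. Applying this to $\omega_0+\omega_\Sigma+T$ proves \eqref{eq:mass}.

Finally, $\int\gamma\wedge\chi^{m-1}$ is a constant multiple of $\int\omega_0\wedge\omega_F^n\wedge\chi^{m-1}$, which is finite. Hence $\pi_*\gamma$ extends across $\{\sigma=0\}$ to a closed positive current $a\omega_{FS}+\ddb G_0$ with $G_0\leq0$. Since $\gamma\leq\pi^*\pi_*\gamma$, we can take $G=G_0\circ\pi$.
\end{proof}

\begin{prop}\label{prop:snc}
Every smooth point of $\Sigma$ near which the divisorial part of $S$ is empty or has simple normal crossings is conical.
\end{prop}

\begin{proof}
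Let $\ell K_X=f^*\mathcal L$ with $\mathcal L$ ample. The compact Lie group $\mathrm{Aut}(Y,\omega_Y)$ acts on the line $H^0(Y,\ell K_Y)$. Its identity component acts trivially, because Killing fields and pluricanonical forms on $Y$ are parallel. After replacing $\ell$ by a multiple, a generator $\tau_Y$ of this line is invariant.

A local generator of $\mathcal L$ then pulls back to $\tau\otimes\tau_Y$, where $\tau$ is a nowhere vanishing local section of $\ell K_{\Sigma^\circ}$. Equation \eqref{eq:base} reads $\omega_\Sigma^m=e^q|\tau|^{2/\ell}$, where $q$ is a continuous local potential of $\omega_\Sigma$. Thus $|\tau|^{2/\ell}$ is integrable, and it is at least $c\chi^m$ by Lemma \ref{lma:log}. It follows that $\tau$ is meromorphic and that $\Delta=-\ell^{-1}\mathrm{div}\,\tau$ is an effective divisor supported in $S$. The pair $(\Sigma,\Delta)$ is klt by the integrability, $\ell(K_\Sigma+\Delta)=\mathcal L$, and $\omega_\Sigma$ is the K\"ahler-Einstein metric of this pair. By \cite[Section 6]{GP}, the K\"ahler-Einstein metric of a klt pair is uniformly equivalent to the model $\omega_\beta$ near every point where the pair is log smooth.
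\end{proof}

\section{Harnack and Schauder estimates on cylinders}\label{sect:cyl}

In this section $B_R\subset\C^m$ is a Euclidean ball. We prove two estimates whose constants do not depend on the ratio between the sizes of the base and the fiber.

\begin{prop}\label{prop:Harnack}
Given $A\geq1$, there are $\e_0,\theta\in(0,1)$ and $C$ with the following property. Let $R\geq1$, and let $\alpha$ be a K\"ahler metric on $B_{10R}$ with $A^{-1}\omega_{\C^m}\leq\alpha\leq A\omega_{\C^m}$. Suppose $\alpha+\omega_Y+\ddb\varphi$ is a K\"ahler metric on $B_{10R}\times Y$ with volume form $e^v(\alpha+\omega_Y)^N$. If $\osc\varphi\leq\e_0R^2$, then
\[
\osc_{B_R\times Y}\varphi\leq(1-\theta)\osc_{B_{10R}\times Y}\varphi+CR^2\sup|v| .
\]
\end{prop}

\begin{proof}
Normalize $0\leq\varphi\leq O=\osc\varphi$ and put $\e=O/(14R^2)$. We may assume that $\sup|v|\leq\e$ and that $\varphi<\e R^2$ somewhere in $B_R\times Y$, since otherwise the conclusion is immediate.

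Fix an embedding $\iota:Y\to\R^l$ with $|\iota|\leq1$. For $|a|<R$ and $|b|<1$, consider
\[
\varphi(\zeta,y)+\e\big(|\zeta-a|^2+\langle b,\iota(y)\rangle\big).
\]
Its infimum is at most $6\e R^2$. It is therefore attained in $B_{4R}\times Y$, at a point where $\varphi\leq7\e R^2=O/2$. Let $E$ be the set of all these minimum points.

On $E$, the real Hessian for $g_{\C^m}+g_Y$ satisfies $\nabla^2\varphi\geq-C\e$. So the eigenvalues $\lambda_i$ of $\ddb\varphi$ with respect to $\alpha+\omega_Y$ are at least $-C\e$. As $\sum\log(1+\lambda_i)=v\leq\e$ and $\e$ is small, also $\lambda_i\leq C\e$. This bounds the trace of the real Hessian, and hence $|\nabla^2\varphi|\leq C\e$ on $E$.

At a minimum point $a=\zeta+(2\e)^{-1}\nabla_\zeta\varphi$, and the component of $b$ tangent to $\iota(Y)$ is dual to $-\e^{-1}d_y\varphi$. These formulas express $(a,b)$ as a smooth function of $(\zeta,y)$ and of the normal component of $b$. This is a map from $B_{4R}$ times the normal bundle of $\iota(Y)$ to $\C^m\times\R^l$. Over $E$, and for normal vectors of length at most one, its differential is bounded and its image contains all admissible $(a,b)$. The area formula gives $|E|\geq cR^{2m}$.

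Now $u=O-\varphi\geq0$ satisfies $\Delta_{\alpha+\omega_Y}u\leq\sup|v|$, because $\log(1+\lambda)\leq\lambda$. Its fiberwise average satisfies $\Delta_\alpha\underline u\leq\sup|v|$ and has mean at least $cO$ on $B_{4R}$. The weak Harnack inequality \cite[Theorem 8.18]{GT} gives $\underline u\geq cO-CR^2\sup|v|$ on $B_{2R}$. The same inequality, applied in finitely many charts of unit size, gives
\[
u(\zeta,y)\geq c\int_{B_1(\zeta)\times Y}u-C\sup|v|\geq cO-CR^2\sup|v|
\]
on $B_R\times Y$.
\end{proof}

For the second estimate, let $\alpha$ be a K\"ahler metric on $B_{1/2}$ which is uniformly equivalent to $\omega_{\C^m}$ and has bounded derivatives of all orders. Let $\delta>0$, let $a(s)\in[1,2]$ be smooth, and put
\[
P=\partial_s-a(s)\Delta_\alpha-\Delta_{\delta\omega_Y} .
\]
We write $\|u\|_{j,\rho}$ for the supremum over $B_\rho\times Y\times[-\rho^2,0]$ of the spatial covariant derivatives of $u$ of order at most $j$, measured by $\alpha+\delta\omega_Y$.

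\begin{prop}\label{prop:Schauder}
For $j\geq0$, $0<\rho'<\rho<\frac12$ and $0<\e<\frac12$, we have
\[
\|u\|_{j+2,\rho'}\leq C\big(\|u\|_{0,\rho}+|\log\e|\,\|Pu\|_{j,\rho}+\e\|Pu\|_{j+1,\rho}\big),
\]
where $C$ depends only on $j,\rho,\rho',\omega_Y$ and the bounds for $\alpha$.
\end{prop}

\begin{proof}
Extend $\alpha|_{B_\rho}$ to a Riemannian metric on $\R^{2m}$ which is Euclidean outside $B_{1/2}$ and has similar bounds. For $p'\leq p$ and $\tau\leq2$, its heat semigroup at time $\tau$ maps $C^{p'}$ to $C^p$ with norm at most $C\tau^{-(p-p')/2}$. On $Y$ we have
\[
\|\nabla^qe^{\tau\Delta}F\|_\infty\leq C\tau^{-(q-q')/2}\|\nabla^{q'}F\|_\infty\qquad(q'\leq q)
\]
for \emph{all} $\tau>0$. Indeed, $\|\nabla^{q'}F\|_\infty$ controls the $C^{q'}$ norm of $F$ minus its mean, and the semigroup decays exponentially on functions of mean zero. This inequality is scale invariant, so it holds for $\delta\omega_Y$ with the same constant.

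The propagator of $P$ over a time interval of length $\tau$ is the product of these two semigroups, which act on different variables. It therefore maps $C^j$ to $C^{j+2}$ with norm at most $C/\tau$, and $C^{j+1}$ to $C^{j+2}$ with norm at most $C/\sqrt\tau$.

Apply Duhamel's formula to $\vartheta u$, where $\vartheta$ is a cutoff in the base and time variables equal to $1$ near the smaller cylinder. For the term $\vartheta Pu$, split the time integral at $\tau=\e^2$. This gives the last two terms of the estimate. The other terms are supported where $\vartheta$ is not constant, and they contain no derivative of $u$ after one integration by parts in the base. On that set all derivatives of the heat kernel of the base are bounded by any power of $\tau$. This absorbs the factor $\tau^{-q/2}$ from $q$ fiber derivatives, so these terms are at most $C\|u\|_{0,\rho}$.
\end{proof}

\section{The fibration near a conical point}\label{sect:cone}

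Fix a conical point, and identify a small neighborhood $V$ of it with a ball around the vertex of $\cC$. Let $r_a$ denote the distance in $\cC$ from $a$, normalized so that $r$ is the distance from the vertex. Put
\[
B(a,\rho)=\{r_a<\rho\},\qquad X_{a,\rho}=f^{-1}(B(a,\rho)).
\]
Let $S_\cC$ be the image in $\cC$ of the hyperplanes $\{z_j=0\}$ with $\beta_j<1$ and of the fixed spaces of the nontrivial elements of $\Gamma$. We need four elementary facts.

\begin{enumerate}
\item[(C1)] A ball of radius $\rho$ has volume $\sim\rho^{2m}$. Its points within distance $\delta\leq\rho$ of $S_\cC$ are covered by $C(\rho/\delta)^{2m-2}$ balls of radius $\delta$.
\item[(C2)] For $z\notin S_\cC$, the ball $B(z,c\dist(z,S_\cC))$ is holomorphically isometric to a Euclidean ball.
\item[(C3)] For $a\in\cC$ and $z\notin S_\cC$, there are holomorphic coordinates $\zeta$ near $z$ with $\omega_\beta=\ddb|\zeta|^2$ and $r_a\leq|\zeta|$, with equality at $z$. Consequently $\ddb r_a^2\leq\omega_\beta$ as currents.
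\item[(C4)] There is $\rho_0\geq10$ such that, if $r(z)\geq\rho_0$, then $B(z,6)$ carries a parallel, real holomorphic unit vector field $\xi$ with $\xi(r)\geq\frac12$.
\end{enumerate}

The first two hold because $\mathbf{x}$ is an equivariant bi-Lipschitz map to Euclidean space, and it takes the preimage of $S_\cC$ to a finite union of proper complex subspaces. For (C3), choose lifts of $z$ and $a$ realizing the distance. Put $\zeta_j=z_j^{\beta_j}-a_j^{\beta_j}$, using arguments that differ by at most $\pi$ at the given point. Then $r^2-r_a^2$ has a pluriharmonic lower support function at every point outside $S_\cC$, and it is continuous, so it is psh. For (C4), near a point $q$ with $r(q)=1$ take the gradient of
\[
\tfrac12(r^2+1-r_q^2)=\mathrm{Re}\sum_{q_j\neq0}\overline{q_j^{\beta_j}}\,z_j^{\beta_j}.
\]
It is parallel and equals $\nabla r$ at $q$. Now use the compactness of $\{r=1\}$ and dilate.

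\begin{lma}\label{lma:lift}
Let $\xi$ be a holomorphic vector field of bounded $\omega_\beta$-length on $U\setminus S_\cC$, where $U\subset V$ is open. Then its horizontal lift extends holomorphically to $f^{-1}(U)$. Moreover, $S=S_\cC$ in $V$.
\end{lma}

\begin{proof}
The lift $\tilde\xi$ is holomorphic over $U\setminus(S\cup S_\cC)$. Since $\xi$ is bounded for $\omega_\Sigma$, the quantity $|\tilde\xi|^2_{\omega_0}$ is at most a constant times the $\omega_\Sigma$-trace of the horizontal part of $\omega_0$. By \eqref{eq:base} and \eqref{eq:mass},
\[
\int|\tilde\xi|^2_{\omega_0}\,\Omega\leq C\int\omega_0\wedge\omega_\Sigma^{m-1}\wedge\omega_F^n<\infty .
\]
Square integrable holomorphic sections extend across analytic sets, so $\tilde\xi$ extends.

Near a point outside $S_\cC$, the base is smooth and all coordinate fields lift, so $f$ is a submersion. Thus $S\subset S_\cC$. Near a point outside $S$, the form $\omega_\Sigma^m$ is smooth and positive. Hence $\prod|z_j|^{2\beta_j-2}$ is comparable to the squared modulus of the Jacobian of $\C^m\to\cC$. The former is locally bounded below and the latter is locally bounded above. So $z_j\neq0$ whenever $\beta_j<1$, and the quotient map is a local isomorphism. Thus the point is not in $S_\cC$.
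\end{proof}

After shrinking $V$, there is a holomorphic function $h$ on $V$ such that $\lambda=\log|h|^2\leq-1$ and $\lambda-L$ is bounded. Note that $h$ vanishes on $S$.

\begin{lma}\label{lma:psi}
After shrinking $V$, there is a function $\psi$ on $f^{-1}(V)$, smooth outside $f^{-1}(S)$, such that $|\psi|\leq C|\lambda|$ and
\begin{equation}\label{eq:psi}
\omega_0+\ddb\psi=\omega_F+\sum_ic_i[E_i] .
\end{equation}
Here $\omega_F$ is extended trivially, $c_i\in\R$, and the $E_i$ are prime divisors contained in $f^{-1}(S)$.
\end{lma}

\begin{proof}
By \eqref{eq:mass}, $\int\gamma\wedge\omega_\Sigma^{m-1}<\infty$. Since $\omega_\beta\geq c\,\omega_{\C^m}$ near the origin, the pull-back of $\gamma$ to $\C^m$ has finite mass. Its trivial extension has a $\Gamma$-invariant psh potential $g\leq0$ near the origin. This descends to $V$ and pulls back to a psh function on $f^{-1}(V)$.

Put $\psi=-w-g\geq-C$. This is the difference of the quasi-psh functions $AL-w$ and $AL+g$, so $\omega_0+\ddb\psi$ is a closed current of order zero. It equals $\omega_F$ outside $f^{-1}(S)$ by \eqref{eq:w}, and \eqref{eq:psi} follows. After shrinking $V$ the sum is finite. Then $\psi+A'\lambda$ is $\omega_0$-psh for large $A'$, and hence locally bounded above.
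\end{proof}

The number $\rho_0$ depends only on $\cC$. Composing our chart with a dilation, we may assume that $V$ contains $\{r\leq4\rho_0\}$. Put $D=\{r\leq\rho_0\}$. The next proposition is the self-similarity on which our induction is based.

\begin{prop}\label{prop:zoom}
For every $z\in D$ there are $z'\in D$ and a biholomorphism $\Psi:X_{z',2}\to X_{z,1}$, covering a biholomorphism of the balls that preserves $S$, such that
\begin{gather*}
\Psi^*r_z=\tfrac12r_{z'},\qquad\Psi^*\omega_\beta=\tfrac14\omega_\beta,\qquad\Psi^*\omega_F=\omega_F,\\
\Psi^*\omega_0=\omega_0+\ddb b\sim\omega_0,\qquad|b|\leq C .
\end{gather*}
The function $b$ is smooth, and the constants do not depend on $z$.
\end{prop}

\begin{proof}
The flow of $r\nabla r$ dilates $B(z,\frac32)$ to a ball of radius $3$ whose center has $r\leq2\rho_0$. As long as the center has $r\geq\rho_0$, move this ball for unit time along the field $-\xi$ of (C4). Each move lowers $r$ at the center by at least $\frac12$. So we arrive at a ball $B(z',3)$ with $r(z')<\rho_0$, without leaving $\{r<3\rho_0\}$.

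All these vector fields are real parts of bounded holomorphic fields. By Lemma \ref{lma:lift} and the properness of $f$, their flows lift to $X$. Let $\Psi$, defined on $X_{z',3}$, be the inverse of the composition of the lifts.

The lifted flows preserve $f^{-1}(S)$, and they preserve $\omega_F$ because they are horizontal. Being flows, they also move each component of $f^{-1}(S)$ within itself. Hence $\Psi$ preserves the right-hand side of \eqref{eq:psi}. So $b=\psi-\psi\circ\Psi$ satisfies $\ddb b=\Psi^*\omega_0-\omega_0$ as currents, and $b$ is smooth by elliptic regularity.

The same $\Psi$, restricted to a fixed relatively compact subset of $X_{z',3}$, serves for all points near $z$. Since $D$ is compact, finitely many maps suffice, and the constants are uniform.
\end{proof}

We end with the counterpart of Lemma \ref{lma:ABP} for upper bounds.

\begin{lma}\label{lma:upper}
Let $W\subset f^{-1}(\{r<4\rho_0\})$ be an $\omega_0$-geodesic ball of radius $\rho$ and center $x_1$. Suppose $u$ is continuous on $W$, $u+\Lambda r^2$ is $\omega_0$-psh with $\Lambda\geq2$, and $\int_We^{au}\omega_0^N\leq A$. Then $u(x_1)\leq C(\rho,a,A)\log\Lambda$.
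\end{lma}

\begin{proof}
Embed $\cC$ in an affine space by $\Gamma$-invariant polynomials $y=(y_i)$. By the {\L}ojasiewicz inequality, $r^2$ is locally a H\"older continuous function of $y$. Hence it is locally H\"older continuous on $f^{-1}(V)$. On a coordinate ball of radius $\Lambda^{-C}$ around $x_1$, the oscillation of $\Lambda r^2$ is therefore bounded. By Jensen's inequality the mean of $u$ on this ball is at most $C\log\Lambda$. The sub-mean value inequality finishes the proof.
\end{proof}

\section{Local estimates of K\"ahler-Ricci flow}\label{sect:local}

We keep the notation of Section \ref{sect:cone}. It is convenient to undo the normalization. With $s=e^t-1$, the metrics
\[
\eta(s)=e^t\omega(t),\qquad\eta_P(s)=e^t\omega_P(t)=s\omega_\Sigma+\omega_F
\]
both solve $\partial_s\eta=-\Ric(\eta)$. Write $\Box=\partial_s-\Delta_\eta$, and put
\[
v=\log\frac{\eta^N}{\eta_P^N}=\log\frac{\eta^N}{s^me^{u_\Sigma}\Omega},\qquad\phi=\int_0^sv\,ds' .
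\]
These functions are continuous on $X$ and smooth on $X^\circ$. They satisfy
\begin{equation}\label{eq:flow}
\ddb v=-\Ric(\eta)-\omega_\Sigma,\qquad\eta=\omega_0+s\omega_\Sigma+\ddb\phi .
\end{equation}
Since $\partial_sv=-\Scal(\eta)-m/s$, Theorem \ref{thm:ST} gives
\begin{equation}\label{eq:ST}
|v|\leq C,\qquad|\Scal(\eta)|+|\partial_sv|\leq C/s\qquad\text{for }s\geq1 .
\end{equation}

Let $z_0\in D$ and let $s_0$ be large. Iterating Proposition \ref{prop:zoom}, we get points $z_k\in D$ and biholomorphisms $\Phi_k:X_{z_k,2}\to X_{z_0,2^{1-k}}$. Put
\[
R_k=2^{-k}\sqrt{s_0},\qquad\eta_k=\Phi_k^*\eta,\qquad\alpha_k=s\Phi_k^*\omega_\Sigma,\qquad v_k=v\circ\Phi_k .
\]
Define $\phi_0=\phi$ and $\phi_{k+1}=\phi_k\circ\Psi+b$, where $\Phi_{k+1}=\Phi_k\circ\Psi$. Then, for $s\in[s_0/2,s_0]$,
\begin{equation}\label{eq:chart}
\begin{gathered}
\eta_k=\omega_0+\alpha_k+\ddb\phi_k,\qquad\partial_s\phi_k=v_k,\\
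c_1R_k^2\,\omega_\beta\leq\alpha_k\leq CR_k^2\,\omega_\beta,\qquad
\eta_k^N=e^{v_k}(\alpha_k+\omega_F)^N\sim R_k^{2m}\omega_0^N .
\end{gathered}
\end{equation}
The last relation uses \eqref{eq:base}. The currents $\alpha_k$ and $\omega_\beta$ have continuous potentials, so they put no mass on analytic sets and the inequalities between them hold across $f^{-1}(S)$. Here and below, constants are independent of $z_0$, $s_0$ and $k$.

Near the vertex, $d$ is comparable to the smaller of $1$ and the distance to $S$ in $\cC$. From now on $d$ denotes the latter quantity. We will prove three propositions, each for all large $s_0$.

\begin{prop}\label{prop:unit}
There is $R_*\geq2$ such that, if $k$ is the last index with $R_k\geq R_*$, then on $X_{z_k,1/2}\times[s_0-1,s_0]$ we have $\eta_k\sim\omega_0$ and $|\nabla^{j,\omega_0}\eta_k|_{\omega_0}\leq C_j$ for all $j$.
\end{prop}

We call the restriction of this $\Phi_k$ to $X_{z_k,1/2}$ the \emph{unit chart} at $(z_0,s_0)$.

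\begin{prop}\label{prop:regular}
Fix $c>0$. If $r(z_0)\leq3$ and $R=\sqrt{s_0}\,d(z_0)\geq c$, then on $f^{-1}(z_0)$ at time $s_0$,
\[
|\nabla^{j,\eta_P}(\eta-\eta_P)|_{\eta_P}\leq C_jR^{-2-j}\log(2+R).
\]
\end{prop}

\begin{prop}\label{prop:Ricci}
If $r(z_0)\leq1$, then $|\nabla^j\Ric(\eta)|_\eta\leq C_j/s_0$ on $f^{-1}(z_0)$ at time $s_0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Multiply the metrics by $e^{-t}$. Propositions \ref{prop:regular}, \ref{prop:unit} and \ref{prop:Ricci} then give (i), (ii) and (iii) respectively, for large $t$ and over a neighborhood of the given conical point. Finitely many such neighborhoods cover $K$. On bounded time intervals the estimates hold by compactness.
\end{proof}

It remains to prove the propositions.

\begin{proof}[Proof of Proposition \ref{prop:unit}]
We first prove estimates that lose a logarithm of $s$, and then improve them one scale at a time.

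\begin{claim}\label{claim:global}
Over $\{r\leq3\rho_0\}$ and for large $s$,
\[
|\phi|\leq C\log s,\qquad\log\tr_\eta\omega_0\leq C\log s,\qquad|v|\leq s^{-1/3}.
\]
\end{claim}

\begin{proof}[Proof of claim]
On $X'$, put
\[
\psi_-=-w+AL-A'u_\Sigma,\qquad\psi_+=-w-G-L+A'u_\Sigma .
\]
By Lemma \ref{lma:log} and \eqref{eq:w}, we can choose $A$ and then $A'$ so that $\psi_\pm\to\pm\infty$ along $X\setminus X'$ and
\[
\omega_0+\ddb\psi_-\geq\omega_F-A'\omega_\Sigma,\qquad
\omega_0+\ddb\psi_+\leq\omega_F+A'\omega_\Sigma .
\]
At a spatial minimum of $\phi-\psi_-$ we have $\eta\geq\omega_F+(s-A')\omega_\Sigma$. So $\partial_s\phi=v\geq m\log(1-A'/s)$ there, for $s>A'$. Likewise $\partial_s\phi\leq m\log(1+A'/s)$ at a spatial maximum of $\phi-\psi_+$. The maximum principle gives
\[
\psi_--C\log s\leq\phi\leq\psi_++C\log s .
\]
The functions $e^{a|\psi_\pm|}$ are integrable for small $a>0$. Apply Lemma \ref{lma:ABP} at a minimum of $\phi$ on $X$, with $\omega=\eta$ and $\Lambda=Cs^m$. It gives $\phi\geq-C\log s$ on all of $X$. Lemma \ref{lma:upper}, with $\Lambda=Cs$, gives $\phi\leq C\log s$ over $\{r\leq3\rho_0\}$.

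The parabolic Chern-Lu inequality and \eqref{eq:flow} give
\begin{equation}\label{eq:CL}
\Box\log\tr_\eta\omega_0\leq C_0\tr_\eta\omega_0,\qquad
\Box\phi\geq\tr_\eta(\omega_0+s\omega_\Sigma)-C,
\end{equation}
where $C_0$ depends only on the curvature of $\omega_0$. For small $\kappa>0$, the function $\log\tr_\eta\omega_0-(C_0+2)\phi+\kappa L$ attains its maximum on $X\times[2,s]$ in $X'$. Unless this happens at time $2$, \eqref{eq:CL} shows that $\tr_\eta\omega_0\leq C$ at that point. The maximum is therefore at most $C\log s$. Letting $\kappa\to0$ gives the second estimate.

Finally, $|\partial_s^2\phi|\leq C/s$ by \eqref{eq:ST}. Taylor's formula on a time interval of length $\sqrt{s\log s}$ gives $|v|=|\partial_s\phi|\leq C\sqrt{(\log s)/s}$.
\end{proof}

In particular,
\begin{equation}\label{eq:vsmall}
R^2|v|\leq1\qquad\text{if }R\leq s_0^{1/8}\text{ and }s\in[s_0/2,s_0].
\end{equation}

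\begin{claim}\label{claim:decay}
There are $\e_1,\theta_1>0$ with the following property. Suppose $R=R_k$ is sufficiently large, $R\leq s_0^{1/8}$, and $O=\osc_{X_{z_k,1}}\phi_k(s_0)\leq\e_1R^2$. Then
\[
\osc_{X_{z_k,1/2}}\phi_k(s_0)\leq(1-\theta_1)O+C\log R .
\]
\end{claim}

\begin{proof}[Proof of claim]
We drop the index $k$ and normalize $0\leq\phi\leq O$. We may assume that $O$ exceeds any fixed constant. Outside $f^{-1}(S)$, \eqref{eq:psi} and \eqref{eq:chart} give
\[
\eta=\alpha+\omega_F+\ddb(\phi-\psi).
\]
Since $D$ is compact, $B(z,\frac1{20})$ contains a Euclidean ball $B(a,10\rho)$ of definite radius over which $\lambda$ and $\psi$ are uniformly bounded. Multiply its flat coordinates by $R$ and apply Proposition \ref{prop:Harnack} to $\phi-\psi$. With \eqref{eq:vsmall} we obtain
\[
\osc_{X_{a,\rho}}\phi\leq(1-\theta)O+C\leq(1-\theta/2)O .
\]
So either $\phi\geq\theta O/4$ on $X_{a,\rho}$, or $O-\phi\geq\theta O/4$ on $X_{a,\rho}$. In these two cases put, respectively,
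\[
u=\phi-\psi-A\lambda\qquad\text{or}\qquad u=O-\phi+\psi-A\lambda,
\]
where $|\psi|\leq(A-1)|\lambda|$. Then $u\geq0$, $u\geq\theta O/4$ on $X_{a,\rho}$, and $u\to+\infty$ along $\{h=0\}$. Outside $\{h=0\}$ we have $\eta=\alpha+\omega_F\pm\ddb u$, with the upper sign in the first case.

On $\{\rho\leq r_a\leq\frac9{10}\}$, consider the barrier
\[
F=\tfrac14\theta O\rho^{\,p}\big(r_a^{-p}-(\tfrac9{10})^{-p}\big).
\]
We have $F\leq u$ on the boundary. Suppose $u-F$ has a negative minimum. It is attained at an interior point where $h\neq0$. Let $\tilde F\leq F$ be obtained by replacing $r_a$ by the function $|\zeta|$ of (C3). Then $\ddb u\geq\ddb\tilde F$ at this point. Since $\alpha\sim R^2\ddb|\zeta|^2$, we can fix $p$ so large that
\[
\tr_\alpha\ddb\tilde F\geq cOR^{-2},\qquad|\ddb\tilde F|_\alpha\leq COR^{-2}.
\]
Taking determinants gives $\pm v\geq cOR^{-2}-C(OR^{-2})^2$. For $\e_1$ small and $O$ large, this contradicts \eqref{eq:vsmall}.

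Hence $u\geq F$. Since $B(z,\frac34)\subset B(a,\frac45)$, we get $u\geq cO$ on $X_{z,3/4}$. It remains to remove the poles.

\textbf{Case 1.} Here $\phi\geq cO+2A\lambda$ on $X_{z,3/4}$. Given $x_0\in X_{z,1/2}$, put $u'=\phi+c_1R^2r_{f(x_0)}^2$. If $\e_1<c_1/64$, then $u'$ attains its minimum over $X_{z,1}$ at some $x_1\in X_{z,5/8}$. By the uniform continuity of $f$, a geodesic ball of definite radius around $x_1$ lies in $X_{z,3/4}$. By (C3) and \eqref{eq:chart}, $\omega_0+\ddb u'\leq\eta$. Lemma \ref{lma:ABP}, applied to $u'-cO$ with $\Lambda=CR^{2m}$, gives
\[
\phi(x_0)=u'(x_0)\geq u'(x_1)\geq cO-C\log R .
\]

\textbf{Case 2.} Here $\phi\leq(1-c)O-2A\lambda$ on $X_{z,3/4}$. By \eqref{eq:chart}, $\phi+CR^2r^2$ is $\omega_0$-psh. Lemma \ref{lma:upper} gives $\phi\leq(1-c)O+C\log R$ on $X_{z,1/2}$.
\end{proof}

For $k\geq1$, put $Q_k=X_{z_k,1}\times[s_0-R_k^2,s_0]$.

\begin{claim}\label{claim:induction}
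There is $R_*\geq2$ such that, for all $k\geq1$ with $R_k\geq R_*$,
\begin{equation}\label{eq:osc}
\osc_{Q_k}\phi_k\leq C\log R_k,\qquad T_k:=\sup_{Q_k}\log\tr_{\eta_k}\omega_0\leq C\log R_k .
\end{equation}
\end{claim}

\begin{proof}[Proof of claim]
Claim \ref{claim:global} gives $|\phi_k|\leq C\log s_0+Ck\leq C\log s_0$. This proves the first estimate when $R_k\geq\frac12s_0^{1/8}$. For $R_k\leq s_0^{1/8}$, by \eqref{eq:vsmall} it suffices to bound $O_k=\osc_{X_{z_k,1}}\phi_k(s_0)$. As long as $O_k\leq\e_1R_k^2$, Claim \ref{claim:decay} and the bound on $b$ give
\[
O_{k+1}\leq(1-\theta_1)O_k+C\log R_k .
\]
Choose $C_1\geq2C/\theta_1$ large enough for the range already treated. Then choose $R_*$ so that $C_1\log R\leq\e_1R^2$ and $\theta_1\log R\geq2\log2$ for $R\geq R_*$. By induction, $O_k\leq C_1\log R_k$.

For the second estimate, let $x'\in X_{z_k,1/2}$ with $h(x')\neq0$, and let $s'\in[s_0-R_k^2/4,s_0]$. Put $A=C_0+1$. On the closure of $Q_k\cap\{s\leq s'\}$, consider
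\[
H=\log\tr_{\eta_k}\omega_0-A\big(\phi_k-\inf_{Q_k}\phi_k+c_1R_k^2r_{f(x')}^2\big)+(s-s')+\kappa\lambda,
\qquad\kappa>0 .
\]
On the parabolic boundary, $H\leq T_k-cR_k^2$. At any other maximum point we have $h\neq0$, and we may replace $r_{f(x')}$ by $|\zeta|$ as in (C3). The inequalities \eqref{eq:CL} hold for $\eta_k$ and $\phi_k$, with $\alpha_k$ in place of $s\omega_\Sigma$. Since $c_1R_k^2\omega_\beta\leq\alpha_k$, they give
\[
0\leq(\partial_s-\Delta_{\eta_k})H\leq-\tr_{\eta_k}\omega_0+C .
\]
Thus $H\leq C$ at such a point.

Evaluate $H$ at $(x',s')$, let $\kappa\to0$, and use the first estimate and $\Psi^*\omega_0\sim\omega_0$. We get
\[
T_{k+1}\leq C\log R_k+\max\{0,\,T_k-cR_k^2\}.
\]
By Claim \ref{claim:global}, $T_1\leq C\log R_1$. Choose $C_2\geq2C$, and increase $R_*$ so that $R_*\geq4$ and $C_2\log R\leq cR^2$ for $R\geq R_*$. By induction, $T_k\leq C_2\log R_k$.
\end{proof}

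For the last index, $R_*\leq R_k<2R_*$. Then \eqref{eq:osc} and the volume form bound in \eqref{eq:chart} give $\eta_k\sim\omega_0$ on $Q_k$. Theorem \ref{thm:local} gives the derivative bounds.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:regular}]
Let $z\in D$, let $s$ be large, and suppose $\sqrt s\,d(z)\geq c$. In the unit chart at $(z,s)$, the center $z_k$ has a definite distance from $S$. Over a ball of definite radius around $z_k$, both $\eta_k$ and $\Phi_k^*\eta_P=\alpha_k+\omega_F$ are K\"ahler-Ricci flows uniformly equivalent to $\omega_0$. By Theorem \ref{thm:local},
\begin{equation}\label{eq:rough}
\eta\sim\eta_P,\qquad|\nabla^{j,\eta_P}\eta|_{\eta_P}\leq C_j\qquad\text{wherever }\sqrt s\,d\geq c .
\end{equation}
This settles the case of bounded $R$.

Now let $R$ be large. By (C2), choose $k\geq1$ with $2^{-k}\sim d(z_0)$ such that $B(z_0,2^{1-k})$ is a Euclidean ball disjoint from $S$. Then $R_k\sim R$, and we replace $R$ by $R_k$. The ball $B(z_k,2)$ misses $S$, so $\psi$ is uniformly bounded on $X_{z_k,1}$.

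Multiply the flat coordinates on $B(z_0,2^{-k})$ by $\sqrt{s_0}$. This identifies $Q_k$ with $B_R\times Y\times[s_0-R^2,s_0]$. Let $\varphi$ be $\phi_k-\psi$ minus a suitable constant. By \eqref{eq:osc},
\begin{equation}\label{eq:MA}
\eta=\eta_P+\ddb\varphi,\qquad\partial_s\varphi=\log\frac{\eta^N}{\eta_P^N},\qquad|\varphi|\leq C\log R .
\end{equation}

We first show that $\ddb\varphi$ is small. Fix a time and a point $\zeta\in B_{R/2}$, and let $o(\rho)$ be the oscillation of $\varphi$ on $B_\rho(\zeta)\times Y$. Put $R'=R^{1/4}\leq s_0^{1/8}$. Proposition \ref{prop:Harnack} and \eqref{eq:vsmall} give
\[
o(\rho/10)\leq(1-\theta)\,o(\rho)+C(\rho/R')^2
\]
whenever $10\leq\rho\leq R'$ and $o(\rho)\leq\e_0\rho^2$. By induction, $o(\rho)\leq C(\rho/R')^{\kappa'}\log R$ for $1\leq\rho\leq R'$ and some $\kappa'\in(0,1)$. For large $R$, this bound implies the smallness condition needed at each step. Thus $o(1)$ is bounded by a negative power of $R$. By \eqref{eq:rough} and elliptic estimates, all derivatives of $\varphi$ of positive order are bounded. Interpolation now gives $\kappa\in(0,1)$ such that
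\begin{equation}\label{eq:small}
|\ddb\varphi|_{\eta_P}\leq CR^{-\kappa}\qquad\text{over }B_{R/2}.
\end{equation}

Next divide the metrics, $\varphi$ and $s-s_0$ by $R^2$, and the base coordinates by $R$. Then $\eta_P$ becomes $a^{-1}\alpha+\delta\omega_Y$, where $\delta=R^{-2}$, $a=s_0/s\in[1,2]$ and $\alpha$ is independent of time. The metric $\alpha$ has uniform bounds of all orders on $B_{1/2}$, by Theorem \ref{thm:local} applied to the flow $a^{-1}\alpha$. In the notation of Proposition \ref{prop:Schauder}, \eqref{eq:MA} becomes
\[
P\varphi=\log\det(1+E)-\tr E,\qquad E=\eta_P^{-1}\ddb\varphi .
\]
For $\rho<\frac12$, the estimates obtained so far read
\[
\|\varphi\|_{0,\rho}\leq CR^{-2}\log R,\qquad\|\varphi\|_{j+2,\rho}+\|P\varphi\|_{j,\rho}\leq C_jR^j .
\]

We prove by induction on $j\geq0$ that $\|\varphi\|_{j+2,\rho}\leq C_{j,\rho}R^{-2}\log R$ for all $\rho<\frac12$. We have
\[
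\|P\varphi\|_{j,\rho}\leq CR^{-\kappa}\|\varphi\|_{j+2,\rho}.
\]
For $j=0$ this follows from \eqref{eq:small}. For $j\geq1$ it follows from the induction hypothesis, since $P\varphi$ vanishes to second order in $E$ and each term of its $j$-th derivative contains at most one factor $\nabla^jE$. Proposition \ref{prop:Schauder} with $\e=R^{-j-3}$ gives
\[
\|\varphi\|_{j+2,\rho'}\leq CR^{-2}\log R+CR^{-\kappa/2}\|\varphi\|_{j+2,\rho}\qquad(\rho'<\rho).
\]
Starting from the bound $C_jR^j$, apply this $\lceil2(j+2)/\kappa\rceil$ times on nested cylinders. This completes the induction. Scaling back proves the proposition.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Ricci}]
In this proof we write
\[
X(z,R)=X_{z,R/\sqrt{s_0}},\qquad Q(z,s,R)=X(z,R)\times[s-R^2,s].
\]
All these sets will lie over $\{r\leq2\}$ and in the time interval $[s_0/2,s_0]$. Integrals and gradients are taken with respect to $\eta(s)$.

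By \eqref{eq:ST} and (C1), the volume of $X(z,R)$ is $\sim R^{2m}$. Moreover, any two points of $X(z,R)$ are joined in $X(z,R+C)$ by a path of length at most $C(R+1)$. To see this, note that the fibers of $f$ are connected and $D$ is compact. So for $z'\in D$, any two points of $X_{z',1/4}$ are joined in $X_{z',1/2}$ by a path of bounded $\omega_0$-length. Now use a chain of unit charts along geodesics of the cone through $z$.

\begin{claim}\label{claim:gradient}
There is $\bar R\geq32R_*$ with the following property. Suppose $\bar R\leq R\leq\sqrt{s_0}/2$ and $\Box u=0$ on $Q(z_0,s_0,R)$. Then on $X(z_0,R/16)$ at time $s_0$,
\[
|\nabla u|\leq CR^{-2m-1}I,\qquad\text{where }I=\sup_{s\in[s_0-R^2,s_0]}\int_{X(z_0,R)}|u| .
\]
\end{claim}

\begin{proof}[Proof of claim]
Put $\rho_1=32R_*$. We first show that, for $\rho\geq\rho_1$ and $Q(z,s,\rho)\subset Q(z_0,s_0,R)$,
\begin{equation}\label{eq:Bernstein}
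\sup_{X(z,\rho/8)\times\{s\}}|\nabla u|\leq\frac C\rho\sup_{Q(z,s,\rho)}|u| .
\end{equation}
Take the map $\Phi_k$ associated with $z$ for which $\rho/2<2^{-k}\sqrt{s_0}\leq\rho$. Let $y=(y_i)$ be the embedding of $\cC$ used in Lemma \ref{lma:upper}. Each $y_i$ is locally Lipschitz for $\omega_\beta$. So the holomorphic function $y_i\circ\Phi_k^{-1}$ has oscillation at most $C/\rho$ on every unit chart centered in $B(z,2^{-k})$. By the Cauchy estimates and Proposition \ref{prop:unit}, its gradient is at most $C/\rho$.

Choose a smooth function of $y$ which equals $1$ on $B(z_k,\frac14)$ and whose restriction to $\cC$ is supported in $B(z_k,\frac12)$. It can be taken from a fixed finite list. Transporting it by $\Phi_k$ gives a cutoff $\vartheta$ with $|\nabla\vartheta|^2+|\Delta_\eta\vartheta|\leq C\rho^{-2}$. Along the flow,
\[
\Box|\partial u|^2=-|\nabla\nabla u|^2-|\nabla\bar\nabla u|^2,\qquad\Box u^2=-2|\partial u|^2 .
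\]
Multiply $\vartheta$ by a cutoff in time. Then $\vartheta^2|\partial u|^2+C\rho^{-2}u^2$ is a subsolution for large $C$, and \eqref{eq:Bernstein} follows as in \cite[Proposition 2.1]{FL}.

For $(x,s)\in Q(z_0,s_0,R)$, put
\[
\rho(x,s)=\min\Big\{R-\sqrt{s_0}\,r_{z_0}(f(x)),\ \sqrt{s-s_0+R^2}\Big\}.
\]
Let $\rho^{2m}|u|$ attain its maximum over $\{\rho\geq\rho_1\}$ at $(x,s)$, and write $\rho=\rho(x,s)$. We show that this maximum is at most $CI$.

If $\rho$ is bounded by a fixed constant, this is the interior $L^1$ to $L^\infty$ estimate in a unit chart. Otherwise $|u|\leq4^m|u(x,s)|$ on $Q(f(x),s,\rho/2)$. By \eqref{eq:Bernstein} and the bound on the length of paths, $|u(\cdot,s)|\geq\frac12|u(x,s)|$ on $X(f(x),c\rho)$ for a small fixed $c>0$. Hence $\rho^{2m}|u(x,s)|\leq CI$.

For $R\geq2\rho_1$ it follows that $|u|\leq CR^{-2m}I$ on $Q(z_0,s_0,R/2)$. Another application of \eqref{eq:Bernstein} proves the claim.
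\end{proof}

By \eqref{eq:flow},
\begin{equation}\label{eq:boxv}
s\,\Box v=\mu:=\tr_\eta(s\omega_\Sigma)-m .
\end{equation}
This holds in the sense of distributions on $X$. The function $\mu$ is integrable, since $\omega_\Sigma$ is a positive current with no mass on $f^{-1}(S)$.

\begin{claim}\label{claim:source}
For $1\leq R\leq\sqrt{s_0}/2$ and $s\in[s_0/2,s_0]$,
\[
\int_{X(z_0,R)}\big(|v|+|\mu|\big)\leq CR^{2m-3/2}.
\]
\end{claim}

\begin{proof}[Proof of claim]
Where $\sqrt{s_0}\,d\geq1$, Proposition \ref{prop:regular} and \eqref{eq:rough} give
\[
|v|+|\mu|\leq C|\eta-\eta_P|_{\eta_P}\leq C(\sqrt{s_0}\,d)^{-3/2}.
\]
By (C1), for $\delta\leq R$ the part of $X(z_0,R)$ where $\sqrt{s_0}\,d\leq\delta$ has volume at most $C\delta^2R^{2m-2}$. Summing over dyadic $\delta$, and adding the part where $\sqrt{s_0}\,d\geq R$, bounds the integral over $\{\sqrt{s_0}\,d\geq1\}$ by $CR^{2m-3/2}$.

The remaining part is covered by $CR^{2m-2}$ unit charts. In each of them $|v|+|\mu|\leq C(1+\tr_{\omega_0}\omega_\beta)$, which has bounded integral.
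\end{proof}

Let $l$ be the last index with $R_l\geq\bar R$. For $1\leq k\leq l$, use Duhamel's formula to solve
\[
\Box u_k=\mathbf 1_{X(z_0,R_k)}\,s_0\Box v\quad\text{on }X\times[s_0-R_k^2,s_0],\qquad u_k(s_0-R_k^2)=0 .
\]
By the scalar curvature bound in \eqref{eq:ST}, the heat propagator is uniformly bounded on $L^1$ on this time interval. So \eqref{eq:boxv} and Claim \ref{claim:source} give $\int_X|u_k|\leq CR_k^{2m+1/2}$ at each time. Since $s_0=4R_1^2$, we also have $\int_{X(z_0,R_1)}|s_0v|\leq CR_1^{2m+1/2}$. Write
\[
s_0v-u_l=(s_0v-u_1)+\sum_{k=2}^l(u_{k-1}-u_k).
\]
The $k$-th of these $l$ terms solves the heat equation on $Q(z_0,s_0,R_k)$. By Claim \ref{claim:gradient}, on the unit chart at $(z_0,s_0)$ and at time $s_0$,
\[
|\nabla(s_0v-u_l)|\leq C\sum_{k=1}^lR_k^{-1/2}\leq C .
\]

Let $W$ be a coordinate ball of definite size in this unit chart, centered at any point of the fiber over $z_0$. As $R_l<2\bar R$, the function $u_l$ is bounded in $L^1$. So there is a number $v_0$ with $\|s_0v-v_0\|_{L^1(W)}\leq C$ at time $s_0$. By \eqref{eq:ST}, the same holds for $s\in[s_0-1,s_0]$.

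By \eqref{eq:chart}, the closed positive current $s_0\omega_\Sigma$ has bounded mass on $W$. On a smaller concentric ball $W'$ it therefore has a potential $q$ with $\|q\|_{L^1(W')}\leq C$. Put $U=s_0v-v_0+q$. By \eqref{eq:flow} and \eqref{eq:boxv},
\[
\ddb U=-s_0\Ric(\eta),\qquad\Box U=-ms_0/s\qquad\text{on }W'\times[s_0-1,s_0].
\]
The function $U$ is bounded in $L^1$. By Proposition \ref{prop:unit}, the operator $\Box$ is uniformly parabolic here and its coefficients have bounded derivatives of all orders. Interior estimates bound all spatial derivatives of $U$ at the center of $W'$ at time $s_0$. Hence $s_0|\nabla^j\Ric(\eta)|_\eta\leq C_j$ there.
\end{proof}

The corollaries now follow.

\begin{proof}[Proof of Corollaries \ref{cor:codim} and \ref{cor:global}]
Let $Z$ be the union of the singular set of $\Sigma$ and the set where the divisorial part of $S$ does not have simple normal crossings. Since $\Sigma$ is normal, $Z$ has codimension at least two. All points outside $Z$ are conical by Proposition \ref{prop:snc}. This proves Corollary \ref{cor:codim}. In cases (a) and (b), $Z$ is empty.

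In case (c), $\Sigma=\Sigma'/G$. Since the resolution is crepant and the action is free in codimension one, $\Omega$ induces a smooth positive volume form on $\Sigma'\times Y$. By \eqref{eq:base} and the uniqueness of bounded solutions of the K\"ahler-Einstein equation, $\omega_\Sigma$ pulls back to the smooth K\"ahler-Einstein metric of $\Sigma'$. Linearizing the stabilizers shows that every point of $\Sigma$ is conical, with $\beta=(1,\dots,1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sharp}]
The upper bound is Theorem \ref{thm:Main} (ii). A rational curve in a fiber has $\omega(t)$-area $Ce^{-t}$. By the Gauss-Bonnet formula with branch points, the induced metric on its normalization has total curvature at least $4\pi$. Its Gauss curvature is at most the holomorphic sectional curvature of $g(t)$, and the lower bound follows.
\end{proof}

\end{document}
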